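\documentclass[a4paper,10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lem}[teor]{Lemma}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}\newcommand{\dd}{\mathtt d}\newcommand{\Do}{\mathcal D_\omega}
\newcommand{\tj}{\mathtt t}\newcommand{\nj}{\mathtt n}\newcommand{\cj}{\mathtt c}\newcommand{\sj}{\mathtt s}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}\newcommand{\jet}[1]{[\![#1]\!]}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{\textbf{Quasi-periodic solutions for quasi-linear generalized\\ KP-II equations in any space dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}
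\maketitle

\begin{abstract}
\noindent We prove a KAM theorem for the \emph{quasi-linear} Hamiltonian generalized KP-II equations, which extend the generalized KdV equations to $d\ge2$ space variables. On almost every flat torus, and for \emph{every} smooth nonlinearity, there are small, reducible, linearly stable quasi-periodic solutions with any number of frequencies. Their amplitudes fill a set of density one at the origin. No twist condition, reversibility or conservation of momentum is required. The linearized operator has variable coefficients at the highest order in all directions. We diagonalize it by means of a basis of WKB Floquet solutions and a KAM scheme, and we conclude by a Nash-Moser iteration.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $d\ge2$ and $z=(x,y)\in\R\times\R^{d-1}$. We study the generalized KP-II equations
\begin{equation}\label{KP}
u_t+u_{xxx}+\partial_x^{-1}\Delta_yu=\partial_x\big[\partial_uf-\partial_x(\partial_{u_x}f)\big]+\nabla_y\cdot(\partial_vf),\qquad v:=\partial_x^{-1}\nabla_yu,
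\end{equation}
on a flat torus. The torus is described by a matrix $A\in GL(d,\R)$: all functions are $2\pi$-periodic in $\theta:=A^Tz\in\T^d$, and $u$ has zero average. The density $f=f(\theta,u,u_x,v)$ is any real function with
\begin{equation}\label{f}
f\in C^\infty(\T^d\times\R^{d+1}),\qquad f=O(|u|^3+|u_x|^3+|v|^3).
\end{equation}
Equation \eqref{KP} is the Hamiltonian PDE $u_t=\partial_x\nabla H$ with
\[
H(u)=\int\frac{u_x^2}2-\frac{|v|^2}2+f(\theta,u,u_x,v)\,d\theta .
\]
The nonlinearity changes the coefficients of both $u_{xxx}$ and $\partial_x^{-1}\Delta_yu$. If the variable $y$ is suppressed, \eqref{KP} is the quasi-linear generalized KdV equation treated by Giuliani \cite{G}.

For $k\in\Z^d$ we write $Ak=(J(k),K(k))\in\R\times\R^{d-1}$. Thus $J(k)=\alpha\cdot k$, where $\alpha$ is the first row of $A$. For almost every $A$ the vector $\alpha$ is diophantine, so $\partial_x^{-1}$ is defined on smooth functions of zero average. The linear waves $e^{\ii(\Omega(k)t+k\cdot\theta)}$ have frequencies
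\begin{equation}\label{disp}
\Omega(k):=J^3-Y,\qquad Y=Y(k):=|K|^2/J .
\end{equation}

Let us place the problem in the literature. KAM theory for PDEs has advanced on two fronts, higher space dimension and nonlinearities with derivatives; see the lecture \cite{Be}, where KP is named among the models. On the first front we mention Bourgain \cite{Bo}, Eliasson-Kuksin \cite{EK} and Procesi-Procesi \cite{PP}, all for bounded perturbations. On the second, after Kuksin \cite{K} and Kappeler-P\"oschel \cite{KP}, quasi-linear equations on the circle were reached by Baldi-Berti-Montalto \cite{BBM}. Giuliani \cite{G} allowed quadratic quasi-linear terms, under non-degeneracy conditions on their coefficients. Later results include the Degasperis-Procesi equation \cite{FGP}, water waves \cite{BBHM}, large tori for KdV \cite{BKM}, and infinite dimensional tori for perturbations of mKdV \cite{WY}.

Much less is known when both difficulties are present. There are results for the Kirchhoff equation \cite{CM}, whose leading coefficient does not depend on space, and for equations of transport type \cite{BM,QG}. Feola-Montalto-Terracina \cite{FMT} recently obtained traveling quasi-periodic gravity waves on generic tori. Their proof rests on the \emph{sublinear} dispersion law and on the conservation of momentum. For superlinear dispersion, You-Yuan \cite{YY} treat a quasi-linear Schr\"odinger equation with at most $d$ frequencies, carried by linearly independent wave vectors. For $d=2$ and $f=-u^3$, \eqref{KP} is integrable and has finite gap solutions \cite{Kr}.

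Our aim is to construct tori of any dimension for the whole class \eqref{KP}. To our knowledge this is the first KAM theorem, with arbitrarily many frequencies, for a PDE in dimension $d\ge2$ with superlinear dispersion whose leading coefficients depend on the solution pointwise.

\subsection{Main result}
We fix \emph{tangential sites} $k_1,\dots,k_\nu\in\Z^d\setminus\{0\}$ and assume only that
\begin{itemize}
\item[$(\mathtt S)$] no two of $k_1,\dots,k_\nu$ are parallel.
\end{itemize}
Put $S:=\{\pm k_1,\dots,\pm k_\nu\}$ and $S^c:=\Z^d\setminus(S\cup\{0\})$. We denote by $H^p_0$ and $H^p_\perp$ the subspaces of $H^p(\T^d,\mathbb C)$ with Fourier support in $\Z^d\setminus\{0\}$ and in $S^c$.

\begin{teor}\label{main}
Let $d\ge2$, $\nu\ge1$ and $p\ge d+2$ be integers, and assume \eqref{f} and $(\mathtt S)$. For almost every $A\in GL(d,\R)$ there is a set $\Xi\subset\R_+^\nu$, of density one at the origin in $\R_+^\nu$, with the following property. For each $\xi\in\Xi$, equation \eqref{KP} has a solution $u=U(\omega t,\theta)$, where $\omega\in\R^\nu$ is diophantine, $U\in C^p(\T^{\nu+d})$, and, as $\xi\to0$,
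\[
\Big\|U-\sum_{j=1}^\nu\xi_j\cos(\varphi_j+k_j\cdot\theta)\Big\|_{C^p}=o(|\xi|),\qquad\omega_j=\Omega(k_j)+o(1).
\]
This solution is reducible and linearly stable. Namely, there are real numbers $\mu_k$, a $\nu\times\nu$ matrix $\mathsf T$, and isomorphisms $\mathbf\Psi(\varphi):\mathbb C^\nu\times\mathbb C^\nu\times H^p_\perp\to H^p_0$, bounded with their inverses uniformly in $\varphi\in\T^\nu$, such that the solutions in $C(\R,H_0^p)$ of the linearized equation are the functions $\mathbf\Psi(\omega t)(\mathsf x,\mathsf y,\mathsf z)$ with
\begin{equation}\label{red}
\dot{\mathsf x}=\mathsf T\mathsf y,\qquad\dot{\mathsf y}=0,\qquad\dot{\mathsf z}_k=\ii\mu_k\mathsf z_k\quad(k\in S^c).
\end{equation}
The directions $\mathsf x$ are tangent to the invariant torus.
\end{teor}

Some comments are in order.
\begin{itemize}
\item The equation and the torus are fixed, and only the amplitudes are selected. There is no analogue of the non-resonance and non-degeneracy conditions on $f$ in \cite{G}.
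\item If $\nu>d$, the solutions are not steady in any moving frame. Indeed $\sum l_jk_j=0$ for some $l\in\Z^\nu\setminus\{0\}$, and steadiness would force $\omega\cdot l=0$.
\item The proof needs the $x$-direction to be diophantine on the torus, so it does not cover rectangular tori aligned with the axes. It also needs the KP-II sign in \eqref{disp}. The regularity $p$ is arbitrary but finite.
\end{itemize}
We now describe the proof.

\medskip\noindent\textbf{The high frequencies.} The group velocity $\nabla\Omega=(3J^2+|K|^2/J^2,-2K/J)$ makes an angle $O(|k|^{-1/2})$ with the $x$-axis. At high frequency all rays therefore follow one diophantine direction, and the linearized equation can be averaged at the highest order. The changes of variables of \cite{BBM,G} cannot do this, because they do not preserve the transverse term. Instead we build, for every $k$, a WKB Floquet solution whose phase is of size $|k|$. One equation, \eqref{ric}, covers all the relative sizes of $J$ and $K$. These solutions form a basis, in which the linearized operator is diagonal up to a smoothing remainder. As in \cite{BBHM}, that remainder is removed under Melnikov conditions which lose derivatives.

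\medskip\noindent\textbf{The tangential directions.} We use an approximate inverse in the sense of Zehnder \cite{Z}, and the isotropy of invariant tori as in \cite{LGJV,BB}. We do not introduce adapted coordinates. We add a finite rank operator that makes the tangential directions hyperbolic, invert, and then undo the modification.

\medskip\noindent\textbf{Measure estimates.} Following the idea of degenerate KAM theory \cite{R,BaBM}, we show that some derivative in $A$ of each divisor is large. The corrections to the normal frequencies are of the same order in $k$ as the frequencies themselves, so this requires their precise structure. Fubini's theorem then gives the result on a fixed torus.

\section{Preliminaries}
\subsection{Functional setting}
Fix a closed ball $\mathcal O\subset GL(d,\R)$ on which the numbers $J_j:=J(k_j)$ do not vanish. Countably many such balls cover almost every $A$. For small $\varepsilon>0$ we set
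\[
\delta:=\varepsilon^{1/10},\quad\gamma:=\varepsilon^{c_0},\quad\dd:=d+2,\quad r:=\nu+7,\quad\mathcal P:=\mathcal O\times[\gamma,1]^\nu .
\]
The parameters are $(A,\xi)\in\mathcal P$, and $\partial^\beta$ denotes derivatives with respect to them.

\medskip\noindent\textbf{Constants}. They are chosen in the order $\tau,\sigma,b_*,M,\sigma_*,s,c_0$. The exponent $\tau$ depends only on $d,\nu$. So does $\sigma$, which denotes a loss of derivatives and may increase finitely many times. We write $a\lesssim b$ for $a\le C\gamma^{-C}b$. Here $C$ may depend on the data and on $b_*,M,\sigma_*,s$, but not on $\varepsilon,\gamma$, the number $\lambda$ below, the Fourier indices, or the step of an iteration. We take $c_0\in(0,1/20)$ so small that, for small $\varepsilon$, the positive powers of $\varepsilon$ met in the proof absorb these factors.

\medskip\noindent\textbf{Norms}. For $n=(l,k)\in\Z^\nu\times\Z^d$, $\lambda\ge1$ and $s\ge0$ let
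\[
[n]:=|l|^{1/\dd}+|k|,\qquad\la n\ra:=1+[n],\qquad W(n):=(1+[n]/\lambda)^s .
\]
If $u(\varphi,\theta)$ has Fourier coefficients $u_n$, put
\[
\|u\|_b:=\sum_n\la n\ra^bW(n)|u_n|,\qquad|u|_b:=\sum_n\la n\ra^b|u_n| .
\]
These are Banach algebra norms, and
\begin{equation}\label{equiv}
\|u\|_b\asymp|u|_b+\lambda^{-s}|u|_{b+s}\quad\text{uniformly in }\lambda.
\end{equation}
Estimates uniform in $\lambda$ will give the tame estimates. For families we set $\|u\|^r_b:=\sum_{|\beta|\le r}\sup_{\mathcal P}\|\partial^\beta u\|_b/\beta!$, and we define $|u|_b^r$ and, for numbers, $|u|^r$ in the same way. The symbol $O(\delta)$ denotes a function with $\|\cdot\|^r_b\lesssim\delta$ for all the indices $b$ in use.

We write $e_k:=e^{\ii k\cdot\theta}$ and $\Do:=\omega\cdot\partial_\varphi$. The averages in $\varphi$ and $\theta$ are $M_\varphi$ and $M_\theta$, and $(g,h):=M_\theta[gh]$. Note that $\sum_n\la n\ra^{-D_0}<\infty$ for $D_0:=\dd(\nu+d)$.

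\begin{lem}\label{phase}
Let $b\ge\dd$ and $s$ be multiples of $\dd$.
\begin{itemize}
\item[(i)] Let $u$ be real, possibly vector valued, with $\|u\|_{b+D_0}\lesssim1$. If the derivatives of $F(\theta,u)$ are $\lesssim\vartheta$ on the range of $u$, then $\|F(\cdot,u)\|_b\lesssim\vartheta$.
\item[(ii)] Let $n\ne0$, and let $\psi$ be real with $\|\nabla_\theta\psi\|_b\le\vartheta[n]$ and $\|\nabla_\varphi\psi\|_b\le\vartheta[n]^\dd$, where $\vartheta\lesssim\delta$. Then for every function $B$ and every constant $B_0$,
\[
|(Be^{\ii\psi})_n|\lesssim(\|B-B_0\|_b+\vartheta|B_0|)\,\la n\ra^{-b}W(n)^{-1}.
\]
\end{itemize}
\end{lem}
\begin{proof}
Give the weight $o=\dd$ to the coordinates $\varphi$ and $o=1$ to the coordinates $\theta$. Given $n\neq0$, choose a coordinate whose component $n_*$ satisfies $|n_*|\ge c[n]^o$, and let $\partial$ be the corresponding derivative. For $oj\le b+s$ we have $\sup|\partial^ju|\le\|u\|_b\lambda^{(oj-b)_+}$. The function $t\mapsto(t-b)_+$ is superadditive, so a product of derivatives of total order $j$ has a bound with the same power of $\lambda$.

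For (ii), integrate by parts $j$ times using $(n_*-\partial\psi)^{-1}\partial$. This gives $n_*^{-j}$ times a sum of products of derivatives of $B$ and of $\partial\psi/n_*$, of total order $j$, multiplied by powers of $(1-\partial\psi/n_*)^{-1}$. Each product contains a derivative of $B$ or a factor of size $\vartheta$. Take $oj=b$ and $oj=b+s$, and keep the better bound.

For (i), the same argument with $\psi=0$, the index $b+D_0$ and the chain rule gives $|F(\cdot,u)_n|\lesssim\vartheta\la n\ra^{-b-D_0}W(n)^{-1}$. Now sum in $n$.
\end{proof}
By the chain rule, (i) also holds for the norms $\|\cdot\|_b^r$. We say that a family of operators $Q$ has \emph{order} $\sigma$ and \emph{size} $\vartheta$ if
\[
\|(\partial^\beta Q)h\|_b\lesssim\vartheta\|h\|_{b+\sigma},\qquad|\beta|\le r,
\]
for all the indices $b$ in use. The size is $1$ unless stated otherwise.

\subsection{Cut-offs}
All objects will be defined on the whole of $\mathcal P$. Let $\chi$ be smooth, equal to $0$ on $[0,1/8]$ and to $1$ on $[1/4,\infty)$. Put $\{\zeta\}_t^{-1}:=\chi(|\zeta|/t)/\zeta$ and
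\[
\la l,m,k\ra:=1+|l|^{1/\dd}+|m|+|k|,\qquad\eta(l,m,k):=(\gamma/\la l,m,k\ra)^\tau,\qquad J_*^{-1}:=\{J(k)\}^{-1}_{\gamma|k|^{-d}}.
\]
From now on $\partial_x^{-1}$ and $\Do^{-1}$ are the Fourier multipliers $-\ii J_*^{-1}$ and $-\ii\{\omega\cdot l\}^{-1}_{\eta(l,0,0)}$. They vanish for $k=0$ and $l=0$ respectively, and they have order $\sigma$.

Given a closed set $G\subset\mathcal P$, we write $E\doteq E'$ if $E$ and $E'$ have the same Taylor polynomial of order $r$ at every point of $G$. For operators this is meant entry by entry. The relation is preserved by products, inverses and $C^r$ limits.

For $0<\varrho\le1$ we use the pointwise norms $|u|_{b,\varrho}:=\sum_{|\beta|\le r}\varrho^{|\beta|}|\partial^\beta u|_b/\beta!$. Since $\mathcal P$ is convex, the formulas of Taylor and Leibniz show that, if $E$ has order $\sigma$ and $E\doteq0$, then
\begin{equation}\label{flat}
|Eh|_{b,\varrho}\lesssim\varrho^r|h|_{b+\sigma,\varrho}\quad\text{at the points within distance $\varrho$ of }G.
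\end{equation}

\section{The nonlinear functional setting}
We look for $u=\varepsilon\,w_x(\omega t,\theta)$. Let $\tilde f:=\varepsilon^{-2}f(\theta,\varepsilon\,\cdot)$. All its derivatives are bounded by $C\varepsilon$ on bounded sets. With $\tilde f$ evaluated at $(\theta,w_x,w_{xx},\nabla_yw)$, we have to find a zero $X=(w,\omega)$ of
\[
\mathcal F(X):=\Do w_x+w_{xxxx}+\Delta_yw-\partial_x[\partial_u\tilde f-\partial_x(\partial_{u_x}\tilde f)]-\nabla_y\cdot(\partial_v\tilde f).
\]
Let $\cj_j:=\cos(\varphi_j+k_j\cdot\theta)$ and $\sj_j:=\sin(\varphi_j+k_j\cdot\theta)$. The first approximation is
\[
X_0=(w_0,\omega_0),\qquad w_0:=\sum_j\xi_jJ_j^{-1}\sj_j,\qquad\omega_0:=(\Omega(k_j))_{j\le\nu}.
\]

\begin{teor}\label{red-thm}
For small $\varepsilon$ there are a family $X_\infty=(w,\omega)$ with $|w-w_0|^r_{\sigma_*}+|\omega-\omega_0|^r\le\delta$ and a closed set $\mathcal C_\varepsilon\subset\mathcal P$ with $|\mathcal P\setminus\mathcal C_\varepsilon|\le C\gamma$ such that, on $\mathcal C_\varepsilon$, $\mathcal F(X_\infty)=0$, $\alpha$ and $\omega$ are diophantine, and the linearized equation has the form \eqref{red}.
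\end{teor}

This implies Theorem \ref{main}. Take $\varepsilon=2^{-n}$. The measures of the sets $(\mathcal O\times[0,1]^\nu)\setminus\mathcal C_{2^{-n}}$ are summable. Hence, for almost every $A$, the measures of their sections at $A$ tend to zero, and
\[
\Xi:=\bigcup_n\{2^{-n}\xi:(A,\xi)\in\mathcal C_{2^{-n}}\}
\]
has density one at the origin. For $\sigma_*$ large, the error in $C^p$ is at most $C\varepsilon\delta$. The amplitudes are at least $\varepsilon\gamma$, and $\delta/\gamma\to0$.

\medskip
In Sections 3--5 we consider a real $C^r$ family $X=(w,\omega)$ on $\mathcal P$ such that
\begin{equation}\label{H}
\|w-w_0\|^r_{\sigma_*}+|\omega-\omega_0|^r\lesssim\delta .
\end{equation}
Then \eqref{H} also holds with $s=0$. No construction will depend on $(\lambda,s)$, so every estimate also holds with $W=1$.

The map $\mathcal F$ is the gradient in $w$ of the integral of $-\frac12w_x\Do w+\frac12w_{xx}^2-\frac12|\nabla_yw|^2+\tilde f$. This functional is invariant under translations of $\varphi$. Therefore, with $P:=d_w\mathcal F(X)$ and $V_j:=\xi_j^{-1}\partial_{\varphi_j}w$,
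\begin{equation}\label{ident}
M_\varphi(V_j,\mathcal F)=0,\qquad PV_j=\xi_j^{-1}\partial_{\varphi_j}\mathcal F,\qquad\Do(g,h_x)=(g,Ph)-(Pg,h).
\end{equation}
The last identity holds because $P-\Do\partial_x$ is symmetric in $\theta$. For the same reason the third order terms containing $\partial_{u_x}\partial_u\tilde f$ and $\partial_{u_x}\partial_v\tilde f$ cancel, and
\begin{equation}\label{P}
P=\Do\partial_x+\partial_x^2\,a\,\partial_x^2+\nabla_y\cdot c\nabla_y+P',\qquad a:=1+\partial^2_{u_x}\tilde f,\quad c:=\mathrm I-\partial_v^2\tilde f .
\end{equation}
Here $P'$ is a combination of $\partial_x^2$, $\partial_x\nabla_y$, $\partial_x$ and $\nabla_y$. Its coefficients, as well as $a-1$ and $c-\mathrm I$, are $O(\delta)$ by Lemma \ref{phase}(i). On functions of zero $\theta$-average, the linearized operator of \eqref{KP} is $\mathcal L:=P\partial_x^{-1}$.

\section{Approximate inverse}
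Define
\[
\tj_j:=\partial_xV_j=-\sj_j+O(\delta),\qquad\pi_j(h):=-2(\sj_j,h),\qquad\ell_j(h):=2J_j(V_j,h).
\]
Note that $J_jV_j=\cj_j+O(\delta)$. Let $\nj_j=\cj_j+O(\delta)$ be the combination of $\cj_1,\dots,\cj_\nu$, with coefficients depending on $\varphi$, for which $\ell_{j'}(\nj_j)=\delta_{jj'}$. We set
\begin{equation}\label{Lp}
\mathcal L'h:=\mathcal Lh+\sum_{j=1}^\nu j\,\big(\pi_j(h)\tj_j-\ell_j(h)\nj_j\big).
\end{equation}
The factors $j$ move the tangential eigenvalues to the distinct real numbers $\pm1,\dots,\pm\nu$. The following result is proved in Section 5.

\begin{prop}\label{inv}
Given $b_*$, let $\sigma_*$ be large and assume \eqref{H}. There are functions $\Lambda_k\in C^r(\mathcal P,\mathbb C)$, with $\Lambda_0:=0$, and an operator $Q$ of order $\sigma$ for $b\le b_*$, such that $\mathcal L'Q\doteq\mathrm I$ on the set $G=G(X)$ defined by
\begin{equation}\label{G}
\begin{gathered}
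|J(k)|\ge\gamma|k|^{-d}\qquad\forall k\ne0,\\
|\ii\omega\cdot l+\Lambda_m-\Lambda_k|\ge\eta(l,m,k)\qquad\forall l\in\Z^\nu,\ m,k\in S^c\cup\{0\},\ (l,m-k)\ne0 .
\end{gathered}
\end{equation}
\end{prop}
From now on $\doteq$ refers to $G(X)$. In particular, $\partial_x\partial_x^{-1}\doteq\mathrm I-M_\theta$ and $\Do\Do^{-1}\doteq\mathrm I-M_\varphi$.

\begin{prop}\label{newton}
Let $b_*$ be large, let $s$ be a multiple of $\dd$, and suppose that $|w-w_0|^r_{\sigma_*}+|\omega-\omega_0|^r\le\delta$. There is a real $C^r$ family $\hat X=(\hat w,\hat\omega)$ such that, with $\mathcal F=\mathcal F(X)$ and for every $\varrho\in(0,1]$:
\begin{itemize}
\item[(a)] $|\hat w|_s^r+|\mathcal F|^r_s\lesssim1+|w|^r_{\sigma_*+s}$;
\item[(b)] $|\hat X|_{0,\varrho}\lesssim|\mathcal F|_{\sigma_*,\varrho}$ at every point of $\mathcal P$;
\item[(c)] $|\mathcal F+d\mathcal F(X)[\hat X]|_{0,\varrho}\lesssim(|\mathcal F|_{\sigma_*,\varrho}+\varrho^r)|\mathcal F|_{\sigma_*,\varrho}$ within distance $\varrho$ of $G(X)$.
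\end{itemize}
\end{prop}
\begin{proof}
Put $g:=-\mathcal F$, which has zero $\theta$-average, and define successively
\begin{gather*}
y_j:=\Do^{-1}\ell_j(g),\qquad h:=Q\Big(g-\sum_jjy_j\nj_j\Big),\qquad x_j:=j\pi_j(h),\\
\hat w:=\partial_x^{-1}h+\sum_j(\Do^{-1}x_j)V_j,\qquad\hat\omega_j:=\xi_j^{-1}M_\varphi x_j .
\end{gather*}
The map $g\mapsto\hat X$ has order $\sigma$, which gives (b). For (a), choose $\lambda^s=1+\delta^{-1}|w-w_0|^r_{\sigma_*+s}$. Then \eqref{H} holds by \eqref{equiv}. Hence $\|\mathcal F\|^r_\sigma\lesssim\delta$ and $\|\hat w\|^r_0\lesssim\delta$, and \eqref{equiv} gives (a).

For (c), let $E_j:=y_j-\ell_j(h)$. By \eqref{Lp},
\begin{equation}\label{Lh}
\mathcal Lh\doteq g-\sum_jjE_j\nj_j-\sum_jx_j\tj_j .
\end{equation}
We have $\partial_{\omega_j}\mathcal F=\xi_j\tj_j$, and $P(xV_j)=xPV_j+(\Do x)\tj_j$ for $x=x(\varphi)$. It follows that
\[
\mathcal F+d\mathcal F(X)[\hat X]\doteq-\sum_jjE_j\nj_j+\sum_j(\Do^{-1}x_j)PV_j .
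\]
By \eqref{ident}, $M_\varphi\ell_j(g)=0$ on all of $\mathcal P$, so $\Do y_j\doteq\ell_j(g)$. Apply $\ell_j$ to \eqref{Lh} and use the last identity in \eqref{ident} for the pair $V_j,\partial_x^{-1}h$. We get
\[
(\Do-j)E_j\doteq\sum_{j'}x_{j'}\ell_j(\tj_{j'})+2J_j(PV_j,\partial_x^{-1}h).
\]
The operator $(\Do-j)^{-1}$ has order $\sigma$. Moreover $M_\varphi\ell_j(\tj_{j'})=0$, because $\partial_{\varphi_j}\partial_x\partial_{\varphi_{j'}}$ is antisymmetric. So \eqref{ident} gives
\begin{equation}\label{iso}
\ell_j(\tj_{j'})\doteq2J_j\Do^{-1}\big[(V_j,PV_{j'})-(PV_j,V_{j'})\big].
\end{equation}
Since $PV_j=\xi_j^{-1}\partial_{\varphi_j}\mathcal F$, the resulting expression for $\mathcal F+d\mathcal F(X)[\hat X]$ is bilinear in $\mathcal F$ and $g$, with coefficients of order $\sigma$. Each use of $\doteq$ adds an error $Eg$, where $E\doteq0$ has order $\sigma$. Thus \eqref{flat} gives (c). Finally, replace $\hat X$ by its real part.
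\end{proof}

\section{Reduction of the linearized operator}
In Sections 5.1 and 5.2 the index $b$ ranges in any prescribed bounded interval. The integers $M$ and $\sigma_*$ are taken large in terms of that interval, but the losses $\sigma$ do not depend on it.

\subsection{Approximate Floquet solutions}
For $(J,K)=Ak$ put
\[
\mathsf D:=3J^4+|K|^2,\qquad\kappa=(\kappa_0,\kappa'):=\frac{(J^4,\ K\otimes K)}{\mathsf D},\qquad\hbar:=\frac{(K,\ JK,\ J^3,\ J^2,\ J)}{\mathsf D}.
\]
These functions are smooth across $J=0$. Give $J$ weight $1$ and $K$ weight $2$. Then $\kappa$ is homogeneous of degree $0$, and the components of $\hbar$ are homogeneous of degree at most $-1$. For real $k$ with $|k|\ge1/2$ we have $\mathsf D\ge c|k|^2$, and therefore
\begin{equation}\label{sym}
|\hbar|\le C|k|^{-1/2},\qquad|J||\hbar|\le C,\qquad|\partial_J^i\partial_K^{i'}(\kappa,\hbar)|\le C\mathsf D^{-i/4-|i'|/2}.
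\end{equation}

We look for a solution $e^{\ii\int\mu(\omega t)dt}g(\omega t,\theta)$ of the equation associated with $P$, in the form
\[
g=e^{\ii J\mathsf S(\varphi,\theta)}e_k,\qquad\mu=\Omega(k)+\frac{\mathsf D}J\rho(\varphi).
\]
Put $\varsigma:=\mathsf S_x$ and $q:=1+\varsigma$, so that $g_x=\ii Jqg$ and $\nabla_yg=\ii(K+J\nabla_y\mathsf S)g$. By \eqref{P},
\[
-g^{-1}(P+\ii\mu\partial_x)g=J\mu q-J^4aq^4+cK\cdot K+(K,JK,J^3,J^2,J)\cdot\mathcal Q .
\]
Here $\mathcal Q$ is a vector of polynomials in the derivatives of $\mathsf S$, of $a-1$, of $c-\mathrm I$ and of the coefficients of $P'$. It has no constant term and does not depend on $k$. Since $J\mu=4J^4-\mathsf D+\mathsf D\rho$, the right hand side equals $\mathsf D\mathcal R$, where
\begin{equation}\label{ric}
\mathcal R:=\rho-\varsigma+\rho\varsigma+\kappa_0\big(1+4\varsigma-a(1+\varsigma)^4\big)+(c-\mathrm I):\kappa'+\hbar\cdot\mathcal Q .
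\end{equation}

We now treat $\kappa$ and $\hbar$ as free variables, with $\kappa$ in the complex polydisc of radius $2$. The unknowns are $\rho(\varphi)$ and a function $\varsigma$ of zero $\theta$-average. In $\mathcal Q$ we put $\mathsf S:=\partial_x^{-1}\varsigma$.

The map $(\varsigma,\rho)\mapsto\rho-\varsigma$ is an isomorphism for each norm $\|\cdot\|_b^r$. For $\hbar=0$ the remaining terms of \eqref{ric} contain no derivatives of the unknowns, and they are either quadratic or multiplied by $O(\delta)$. The contraction principle gives a solution $(\varsigma_0,\rho_0)(\kappa)=O(\delta)$, holomorphic in $\kappa$ and real for real $\kappa$. The linearization at this solution is again invertible. We use its inverse to determine recursively the Taylor coefficients in $\hbar$, each at the cost of $\sigma$ derivatives.

This gives polynomials $\varsigma,\rho$ in $\hbar$ of degree less than $M$, equal to $\varsigma_0,\rho_0$ at $\hbar=0$, such that $\mathcal R$ contains only monomials of degree at least $M$. The coefficients of $\varsigma$, $\rho$ and $\mathcal R$ are $O(\delta)$ and holomorphic in $\kappa$.

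For $k\in S^c$ we evaluate these functions at $\kappa(Ak),\hbar(Ak)$, and we replace $1/J$ by $J_*^{-1}$ in $\mu$ and in $\Omega(k)$. Let $\mathsf S_0:=\partial_x^{-1}\varsigma_0$ and define
\begin{equation}\label{defs}
\begin{gathered}
\mathsf n:=M_\theta[|g|^2\Re q],\qquad B_k:=\mathsf n^{-1/2}qe^{\ii J(\mathsf S-\mathsf S_0)},\qquad\psi_k:=J\mathsf S_0,\\
\mu_k^0:=M_\varphi\Re\mu,\qquad\tau_k:=\Do^{-1}\Re\mu,\qquad h_k:=\mathsf n^{-1/2}e^{\ii\tau_k}qg=B_ke^{\ii(\psi_k+\tau_k)}e_k .
\end{gathered}
\end{equation}
For $k\in S\cup\{0\}$ put $B_k:=1$ and $\psi_k:=0$.

\begin{lem}\label{wkb}
The functions $\psi_k$ and $\tau_k$ are real, and
\begin{equation}\label{amp}
\begin{gathered}
\|B_k-1\|_b\lesssim\delta,\qquad\|\psi_k-\psi_m\|_b\lesssim\delta|k-m|,\qquad\|\tau_k\|_b\lesssim\delta|k|^\dd,\\
\|B_k-1\|^r_b+\|\psi_k\|_b^r+\|\tau_k\|_b^r\lesssim\delta|k|^\sigma .
\end{gathered}
\end{equation}
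For $k\in S^c$ we have $M_\theta h_k\doteq0$ and
\begin{equation}\label{quasi}
(\mathcal L+\ii\mu_k^0)h_k\doteq\mathcal E_kh_k,\qquad\|\mathcal E_k\|_b^r\lesssim\delta|k|^{\sigma-M/2}.
\end{equation}
\end{lem}
\begin{proof}
Since $|J||\hbar|\le C$, we have $\|J(\mathsf S-\mathsf S_0)\|_b\lesssim\delta$. As $\mathsf S_0$ is real, $|g|^2$, $\mathsf n$ and $B_k$ are within $\lesssim\delta$ of $1$. By \eqref{sym}, the gradient of $J\mathsf S_0(\kappa)$ in $(J,K)$ is $\lesssim\delta$ outside a fixed ball. This gives the Lipschitz bound; if $k$ or $m$ lies in $S\cup\{0\}$, use $\|\psi_k\|_b\lesssim\delta|k|$ instead. The bound for $\tau_k$ follows from $|\mathsf DJ_*^{-1}|\lesssim|k|^3+|k|^{d+2}$. Each derivative in the parameters costs a fixed power of $|k|$. This proves \eqref{amp}.

Next, $\ii Jqg\doteq g_x$, so $M_\theta h_k\doteq0$. Since $P$ annihilates functions of $\varphi$ alone,
\[
(\mathcal L+\ii\mu)(qg)\doteq Eg,\qquad E:=\ii\mathsf DJ_*^{-1}\mathcal R .
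\]
By \eqref{sym}, $\|E\|_b^r\lesssim\delta|k|^{\sigma-M/2}$. The function $2J|g|^2\Im q\doteq-\partial_x|g|^2$ has zero average, so $(\bar g,g_x)\doteq\ii J\mathsf n$. The last identity in \eqref{ident}, applied to $\bar g$ and $g$, now gives
\[
\Do\mathsf n\doteq2\mathsf n\Im\mu+2\Re M_\theta[E|g|^2].
\]
Thus the factor $\mathsf n^{-1/2}$ compensates $\Im\mu$ up to a small error, and $e^{\ii\tau_k}$ compensates $\Re\mu-\mu_k^0$. We obtain \eqref{quasi} with $\mathcal E_k:=E/q-\mathsf n^{-1}\Re M_\theta[E|g|^2]$.
\end{proof}

\subsection{The change of basis}
Define $\varphi$-dependent operators $\Phi_0$ and $T$ by
\begin{gather*}
\Phi_0e_k:=B_ke^{\ii\psi_k}e_k\quad(k\in\Z^d),\\
Te_k:=e^{\ii\tau_k}e_k\quad(k\in S^c),\qquad Te_{k_j}:=-\sj_j,\qquad Te_{-k_j}:=\cj_j .
\end{gather*}
Adjoints are taken in $L^2(\T^d)$ for each $\varphi$.

\begin{lem}\label{basis}
The operators $\Phi_0-\mathrm I$ and $\Phi_0^*-\mathrm I$ have order $\sigma$ and size $\delta$. The operator $\Phi_0$ is invertible, and $\Phi_0^{-1}$, $T^{\pm1}$, $T^*$ have order $\sigma$. Moreover $\Phi_0(\varphi)^{\pm1}$ have norm $\lesssim1$ on $H^p(\T^d)$.
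\end{lem}
\begin{proof}
\textit{Order.} An entry of $\partial^\beta(\Phi_0-\mathrm I)$, with indices $n,n'\in\Z^{\nu+d}$, is the Fourier coefficient of index $n-n'$ of $\partial^\beta(B_ke^{\ii\psi_k}-1)$. Here $k$ is the space component of $n'$. By \eqref{amp} the entry is $\lesssim\delta|k|^\sigma$. If $[n-n']\ge|k|/2$, Lemma \ref{phase}(ii) improves this to $\delta\la n-n'\ra^{-b'}W(n-n')^{-1}$, with $b'$ as large as we wish. These entries define an operator that is bounded without loss. The other entries satisfy $[n]\le2[n']$ and $|k|\le2[n']$, and there are $\lesssim\la n'\ra^{D_0}$ of them in each column. This proves the claim for $\Phi_0-\mathrm I$.

The same argument applies when $k$ is the space component of $n$, hence to the adjoint. Without the factor $\delta$ it applies to $T^{\pm1}$ and $T^*$, because $\|\nabla_\varphi\tau_k\|_b\lesssim\delta[n-n']^\dd$ when $[n-n']\ge|k|/2$.

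\textit{The Gram operator.} The entries of $\Gamma:=\Phi_0^*\Phi_0$ are the Fourier coefficients of index $n=(l,m-k)$ of $B_k\overline{B_m}e^{\ii(\psi_k-\psi_m)}$. By the Lipschitz bound in \eqref{amp}, Lemma \ref{phase}(ii) applies for \emph{every} $n\ne0$. So all entries of $\Gamma-\mathrm I$ are $\lesssim\delta\la n\ra^{-b'}W(n)^{-1}$. Hence $\Gamma-\mathrm I$ has norm $\lesssim\delta$ for $\|\cdot\|_b$, and also on $L^2(\T^d)$ and $H^p(\T^d)$ for each $\varphi$. The entries of $\partial^\beta\Gamma$ have an additional factor $(1+|k|+|m|)^\sigma$. Differentiating the inverse, we see that $\Gamma^{-1}$ has order $\sigma$.

\textit{Completeness.} Fix $\varphi$. Multiply $B_k-1$ and $\psi_k$ by $\min\{1,(2-|k|/N)_+\}$, and call $\Phi^N$ the resulting operator. The first two bounds in \eqref{amp} hold uniformly in $N$, so the Gram operator of $\Phi^N$ is close to $\mathrm I$. Being injective and a finite rank perturbation of $\mathrm I$, $\Phi^N$ is invertible. Therefore $\|(\Phi^N)^*h\|_{L^2}\ge\frac12\|h\|_{L^2}$.

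If $h$ is a trigonometric polynomial, then $(\Phi^N)^*h\to\Phi_0^*h$ in $L^2$. Indeed their coefficients agree for $|k|\le N$, and they decay like $|k|^{-d-1}$ uniformly in $N$. Thus $\Phi_0^*$ is bounded below, $\Phi_0$ is onto, and $\Phi_0^{-1}=\Gamma^{-1}\Phi_0^*$.

\textit{Sobolev bounds.} The operators $\Phi_0(\varphi)$ and $\Phi_0^*(\varphi)$ are bounded on $L^2$, and their entries are $\lesssim|m-k|^{-p-d-1}$ unless $|m|\asymp|k|$. A dyadic decomposition gives boundedness on $H^p$.
\end{proof}

Let $\Pi:=\mathrm I-M_\theta$. On functions of zero $\theta$-average put $\Phi:=\Pi\Phi_0T$ and $\Phi^-:=T^{-1}\Pi\Phi_0^{-1}$. By Lemma \ref{wkb}, $\Pi\Phi_0\doteq\Phi_0\Pi$. Hence $\Phi\Phi^-\doteq\mathrm I\doteq\Phi^-\Phi$. Define
\[
\Lambda^0_k:=-\ii\mu_k^0\quad(k\in S^c),\qquad\Lambda^0_{\pm k_j}:=\pm j,\qquad\mathcal D_0:=\Do+\operatorname{diag}\Lambda_k^0 .
\]
For an operator $R(\varphi)$ with $Re_k=\sum_{l,m}R_{mk}(l)e^{\ii l\cdot\varphi}e_m$ we set
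\[
\tn R_b:=\sum_{l,m,k}\la l,m,k\ra^b\,\mathsf w(l,m,k)\,|R_{mk}(l)|^r,\qquad\mathsf w(l,m,k):=\sup_{l'}\frac{W(l+l',m)}{W(l',k)}\ge1 .
\]
The weight $\mathsf w$ is submultiplicative. Hence $\|Rh\|_b^r\le\tn R_b\|h\|_b^r$ and
\[
\tn{RR'}_0\le\tn R_0\tn{R'}_0,\qquad\tn{RR'}_b\le C_b\big(\tn R_b\tn{R'}_0+\tn R_0\tn{R'}_b\big).
\]
Since $W(l+l',m)\lesssim W(l,m)+W(l',0)$, we also have
\begin{equation}\label{w}
\mathsf w(l,m,k)\lesssim1+W(l,m)/W(0,k).
\end{equation}

\begin{lem}\label{smooth}
For any prescribed $\mathsf B$, if $M$ and $\sigma_*$ are large, then $\mathcal L'\Phi\doteq\Phi(\mathcal D_0+R_0)$ with $\tn{R_0}_{\mathsf B}\lesssim\delta$.
\end{lem}
\begin{proof}
We first show that $(\mathcal L'-\Lambda_k^0)\Phi e_k\doteq F_k$, where $M_\theta F_k=0$ and, for any prescribed $b$,
\begin{equation}\label{col}
\|F_k\|_b^r\lesssim\delta|k|^{-b}W(0,k).
\end{equation}
For $k\in S$ this follows from \eqref{Lp}, since $\mathcal L\sj_j$ and $\mathcal L\cj_j$ are $O(\delta)$.

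Let $k\in S^c$. By Lemma \ref{basis}, $\|h_k\|^r_b\lesssim|k|^{b+\sigma}W(0,k)$. So $\Pi(\mathcal E_kh_k)$ satisfies \eqref{col} for $M$ large. It remains to treat the finite rank terms in \eqref{Lp}. The function $\ell_j(\Phi e_k)$ is the conjugate of the $k$-th Fourier coefficient in $\theta$ of
\[
T^*\Phi_0^*\Pi(2J_jV_j)=2T^*\cj_j+O(\delta),
\]
and $T^*\cj_j$ is supported in $S$. The same argument applies to $\pi_j$. Hence
\begin{equation}\label{fr}
\|\ell_j(\Phi e_k)\|_b^r+\|\pi_j(\Phi e_k)\|_b^r\lesssim\delta|k|^{-b}\qquad(k\in S^c),
\end{equation}
and \eqref{col} follows.

Set $R_0e_k:=\Phi^-F_k$. These columns satisfy \eqref{col}, both with the weight $W$ and with $W=1$. By \eqref{w},
\[
\mathsf w(l,m,k)\,|(R_0)_{mk}(l)|^r\lesssim\delta\la l,m,k\ra^{-b}
\]
for any prescribed $b$, and we can sum. The identity extends from the functions $e_k$ to all functions because $\mathcal L'(xh)\doteq x\mathcal L'h+(\Do x)h$ for $x=x(\varphi)$.
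\end{proof}

\subsection{KAM reducibility and inversion of $\mathcal L'$}
\begin{proof}[Proof of Proposition \ref{inv}]
Let $N_n:=2^{(3/2)^n}$, and take $\mathsf B$ large in terms of $\sigma,\tau,b_*$. Suppose that $\mathcal D_n=\Do+\operatorname{diag}\Lambda^n_k$ and $R_n$ are given. Split $R_n=R_n^\le+R_n^>$ according to whether $\la l,m,k\ra\le N_n$ or not. Let $[R_n]$ be the part of $R_n^\le$ with $l=0$ and $m=k$. Define
\begin{gather*}
(U_n)_{mk}(l):=-(R_n^\le-[R_n])_{mk}(l)\,\{\ii\omega\cdot l+\Lambda^n_m-\Lambda^n_k\}^{-1}_{\eta(l,m,k)},\\
\mathcal D_{n+1}:=\mathcal D_n+[R_n],\qquad R_{n+1}:=(\mathrm I+U_n)^{-1}\big(R_n^>+R_nU_n-U_n[R_n]\big).
\end{gather*}
As long as $|\Lambda_k^n-\Lambda_k^0|^r\le1$, we have $\tn{U_n}_b\lesssim N_n^\sigma\tn{R_n^\le}_b$. Put $x_n:=\tn{R_n}_0$ and $y_n:=\tn{R_n}_{\mathsf B}$. If $N_n^\sigma x_n\lesssim\delta^{1/2}$, the product estimates give
\[
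x_{n+1}\lesssim N_n^\sigma x_n^2+N_n^{-\mathsf B}y_n,\qquad y_{n+1}-y_n\lesssim N_n^\sigma x_ny_n .
\]
For $\mathsf B\ge8\sigma$ we obtain by induction $x_n\le\delta^{1/2}N_n^{-\mathsf B/2}$ and $y_n\le2y_0$. In particular $\tn{U_n}_{\mathsf B/4}\lesssim\delta^{1/2}N_n^{-\mathsf B/8}$. So the limits $\Lambda_k:=\lim\Lambda_k^n$ and $\mathcal U:=(\mathrm I+U_0)(\mathrm I+U_1)\cdots$ exist on all of $\mathcal P$, and
\begin{equation}\label{kam}
|\Lambda_k-\Lambda_k^n|^r\lesssim\delta^{1/2}N_n^{-\mathsf B/2},\qquad\tn{\mathcal U^{\pm1}-\mathrm I}_{\mathsf B/4}\lesssim\delta^{1/2}.
\end{equation}

Consider a point of $G(X)$ and a divisor used at step $n$. If $m\ne k$ and one of them lies in $S$, its real part has modulus at least $1/2$. If $m=k$, it equals $\ii\omega\cdot l$, and \eqref{G} applies with $m=k=0$. In the remaining cases its modulus is at least $\eta(l,m,k)/2$, by \eqref{G} and \eqref{kam} with $\mathsf B\ge2\tau$. Thus all the cut-offs of step $n$ equal $1$ near this point, and
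\[
(\mathcal D_n+R_n)(\mathrm I+U_n)\doteq(\mathrm I+U_n)(\mathcal D_{n+1}+R_{n+1}).
\]
Passing to the limit and setting $\Psi:=\Phi\,\mathcal U$, we find
\begin{equation}\label{diag}
\mathcal L'\Psi\doteq\Psi(\Do+\operatorname{diag}\Lambda_k).
\end{equation}
The operator $Q:=\Psi\operatorname{diag}\big(\{\ii\omega\cdot l+\Lambda_k\}^{-1}_{\eta(l,k,0)}\big)\,\mathcal U^{-1}\Phi^-$ has the required properties.
\end{proof}

The estimates of this section remain valid if $X$ depends on one more parameter. Let $X$ and $X'$ satisfy the hypothesis of Proposition \ref{newton}. Parametrize the line through them with speed $\delta$, and apply the estimates along the segment that joins them. This gives
\begin{equation}\label{lip}
|\Lambda_k(X)-\Lambda_k(X')|\lesssim|k|^\sigma|X-X'|^r_{\sigma_*}.
\end{equation}

\section{The Nash-Moser nonlinear iteration}
We take $\sigma_*\ge\sigma$ a multiple of $\dd$, and set
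\[
s:=120\sigma_*,\qquad\epsilon_n:=\varepsilon^{\frac12(5/4)^n},\qquad\varrho_n:=\epsilon_n^{1/(2r)},\qquad L_n:=\epsilon_n^{-1/(20\sigma_*)} .
\]
Let $\Pi_n$ be the Fourier projection on $\la(l,k)\ra\le L_n$. It acts as the identity on the component $\omega$.

\begin{teor}[Nash-Moser]\label{NM}
There are real $C^r$ families $X_n=(w_n,\omega_n)$ on $\mathcal P$, starting from $X_0$, with the following properties. Put $G_{-1}:=\mathcal P$ and $G_n:=G_{n-1}\cap G(X_n)$. Then, for all $n\ge0$:
\begin{itemize}
\item[$(\mathcal P1)_n$] $|X_n-X_{n-1}|^r_{\sigma_*}\le\epsilon_{n-1}^{1/4}$, if $n\ge1$;
\item[$(\mathcal P2)_n$] $|\mathcal F(X_n)|_{0,\varrho_n}\le\epsilon_n$ within distance $\varrho_n$ of $G_{n-1}$;
\item[$(\mathcal P3)_n$] $|w_n|^r_{\sigma_*+s}\le\epsilon_n^{-3}$.
\end{itemize}
\end{teor}
\begin{proof}
The case $n=0$ holds because $|\mathcal F(X_0)|_0^r\lesssim\varepsilon$. Assume the statements up to $n$. Since $\sum\epsilon_n^{1/4}\le\delta$, Proposition \ref{newton} applies to $X_n$ and gives $\hat X$.

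Choose a smooth function $\chi_n$ that equals $1$ within distance $\varrho_n/2$ of $G_n$, vanishes beyond distance $\varrho_n$, and satisfies $|\partial^\beta\chi_n|\le C\varrho_n^{-|\beta|}$. Set $X_{n+1}:=X_n+\chi_n\Pi_n\hat X$. By (a),
\[
|w_{n+1}|^r_{\sigma_*+s}\lesssim\varrho_n^{-r}L_n^{\sigma_*}\epsilon_n^{-3}=\epsilon_n^{-3.55},
\]
which gives $(\mathcal P3)_{n+1}$. On the support of $\chi_n$, by (a) and $(\mathcal P2)_n$,
\[
|\mathcal F(X_n)|_{\sigma_*,\varrho_n}\lesssim L_n^{\sigma_*}\epsilon_n+L_n^{\sigma_*-s}\epsilon_n^{-3}\lesssim\epsilon_n^{0.95}.
\]
There (b) gives $|\Pi_n\hat X|_{\sigma_*,\varrho_n}\lesssim\epsilon_n^{0.9}$. Hence $|X_{n+1}-X_n|^r_{\sigma_*}\lesssim\epsilon_n^{0.4}$, which gives $(\mathcal P1)_{n+1}$.

Within distance $\varrho_{n+1}\le\varrho_n/2$ of $G_n$ we have $\chi_n=1$. There
\[
\mathcal F(X_{n+1})=\big(\mathcal F(X_n)+d\mathcal F(X_n)[\hat X]\big)-d\mathcal F(X_n)[(\mathrm I-\Pi_n)\hat X]+\mathcal Q_n,
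\]
where $\mathcal Q_n$ is the quadratic Taylor remainder. In the norm $|\cdot|_{0,\varrho_n}$, the first term is $\lesssim\epsilon_n^{1.45}$ by (c). The second is $\lesssim L_n^{\sigma_*-s}\epsilon_n^{-3}=\epsilon_n^{2.95}$ by (a). The third is $\lesssim\epsilon_n^{1.8}$ by Lemma \ref{phase}(i). This proves $(\mathcal P2)_{n+1}$.
\end{proof}

The sequence converges to a family $X_\infty$ with $|X_\infty-X_0|^r_{\sigma_*}\le\delta$, and $\mathcal F(X_\infty)=0$ on the closed set
\[
\mathcal C_\varepsilon:=G(X_\infty)\cap\bigcap_{n\ge0}G(X_n).
\]

\subsection{Measure estimates}
In this subsection $\xi$ is fixed and derivatives are taken in $A$. The constants $c,C$ are independent of $\gamma$ and $\tau$. Let $\mathcal O_\gamma\subset\mathcal O$ be the set where the first line of \eqref{G} holds; then $|\mathcal O\setminus\mathcal O_\gamma|\le C\gamma$. Put $\jet g_n:=\max_{|\beta|\le n}|\partial^\beta g(A)|$.

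\begin{lem}[Transversality]\label{trans}
Let $X$ satisfy \eqref{H}, let $(l,m,k)$ be as in \eqref{G}, and put $\phi:=\Im(\ii\omega\cdot l+\Lambda_m-\Lambda_k)$. Then $\jet\phi_{r-1}\ge c$ at every point of $\mathcal O_\gamma$.
\end{lem}
\begin{proof}
If $m=k$ we may take $m=k=0$. With the convention $\Omega(0)=Y(0)=0$, put
\[
\phi_0:=\sum_jl_j\Omega(k_j)-\Omega(m)+\Omega(k),\qquad\mathcal N:=|l|+|m-k|(|m|+|k|)^2\ge1 .
\]

\textit{Step one: $\phi_0$ is not identically zero.} Suppose that it is. The terms $J^3$ and the terms $Y$ have different degrees in $\alpha$, so they cancel separately. We have $Y(te)=tY(e)$, and the functions $Y(e)$ for pairwise non-parallel vectors $e$ are linearly independent, because their poles differ. So the identity for $Y$ splits according to the lines through the origin.

If $m=k=0$, this gives $l=0$, which is excluded. Otherwise it shows that $m$ and $k$ lie on lines $\R k_j$, and that $l_j=0$ on every line containing no nonzero vector among $m,k$. At most two lines remain, so the cubic identity splits as well.

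Fix one of these lines. Write $m=tk_j$ if $m$ lies on it, and put $t=0$ otherwise. Define $t'$ in the same way from $k$. Then $t\ne t'$ and $l_j=t-t'=t^3-t'^3$. Hence $t^2+tt'+t'^2=1$, that is,
\[
3(t+t')^2=4-l_j^2 .
\]
If $|l_j|=2$, then $t=-t'=\pm1$. If $|l_j|=1$, then one of $t,t'$ is $0$ and the other is $\pm1$. In both cases $m$ or $k$ belongs to $S$, a contradiction.

\textit{Step two: $\jet{\phi_0}_{r-2}\ge c\mathcal N$.} Multiply $\phi_0$ by $J_1\cdots J_\nu\,(J(m)/|m|)(J(k)/|k|)$, omitting the factors that correspond to zero vectors. The result is a polynomial $\mathsf p(A)$ of degree at most $\nu+5=r-2$, and its norm satisfies $\|\mathsf p\|\le C\jet{\phi_0}_{r-2}$.

For polynomials of bounded degree, the norm of a product is comparable to the product of the norms. Also $|m^{\otimes3}-k^{\otimes3}|\asymp|m-k|(|m|+|k|)^2$. So the part of $\mathsf p$ coming from the terms $J^3$ has norm at least $c|m-k|(|m|+|k|)^2-C|l|$. The part coming from the terms $Y$ has norm at least $c|l|-C(|m|+|k|)$, by the independence of the $Y(k_j)$. Consequently $\|\mathsf p\|\ge c\mathcal N-C\mathcal N^{1/2}$. This proves the claim for large $\mathcal N$. The other triples are finite in number, and Step one applies to them.

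\textit{Step three: the form of the correction.} Let $\delta':=\delta^{1/3}$. Near a point of $\mathcal O_\gamma$, by \eqref{defs},
\[
\mu_k^0-\Omega(k)=\frac{\mathsf D}J\,\bar\rho(\kappa,\hbar;A),\qquad\bar\rho:=M_\varphi\Re\rho .
\]
The function $\bar\rho$ does not depend on $k$, and the derivatives of it that we use are bounded by $\delta'$. Let $\kappa_*:=(1/3,0)$ and $\hbar_*:=J^3/\mathsf D$. Then
\[
\frac{\mathsf D}J=3J^3+Y,\qquad\frac{\mathsf D}J(\kappa-\kappa_*)=\Big(-\frac Y3,\frac{K\otimes K}J\Big),\qquad\frac{\mathsf D}J\hbar=\Big(\frac KJ,K,J^2,J,1\Big).
\]
Expand $\bar\rho$ at $(\kappa_*,0)$ by Taylor's formula with a first order integral remainder. Then expand in the same way the coefficient of $J^2$, using $J^2=\hbar_*\mathsf D/J$ and $\hbar_*J^2=\kappa_0J$. We obtain
\[
\mu_k^0-\Omega(k)=\mathsf c_3(A)J^3+\mathsf c_2(A)J^2+\mathsf r(k),\qquad\mathsf r(k)=\Big(\frac{K\otimes K}J,\frac KJ,K,J,1\Big)\cdot\mathsf g(\kappa,\hbar;A),
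\]
where $\mathsf c_2,\mathsf c_3,\mathsf g$ and their derivatives are bounded by $C\delta'$. Put $\mathsf r(0):=0$. By \eqref{H} and \eqref{kam},
\begin{equation}\label{dec}
\jet{\phi-\phi_0+\mathsf r(m)-\mathsf r(k)}_{r-1}\le C\delta'\mathcal N .
\end{equation}
By \eqref{sym}, the operators $J\partial_J$ and $|k|\partial_K$ preserve the bound $|\mathsf r(k)|\le C\delta'|k|^2/|J|$. Hence, for $n\le r-1$,
\begin{equation}\label{rb}
\jet{\mathsf r(k)}_n\le C\delta'|k|\,(|k|/|J|)^{n+1}.
\end{equation}
Suppose moreover that $|m-k|\le\vartheta|m|$ and $|J(m)-J(k)|\le\vartheta|J(m)|$, with $\vartheta$ small. Then the mean value theorem gives
\begin{equation}\label{rl}
\jet{\mathsf r(m)-\mathsf r(k)}_n\le C\delta'\vartheta|m|\,(|m|/|J(m)|)^{n+1}.
\end{equation}

\textit{Step four: conclusion.} Put $\mathsf v:=m/J(m)$ and $\mathsf v':=k/J(k)$, the zero vector being sent to zero. Put $Y:=Y(m)$ and $Y':=Y(k)$. By symmetry we may assume $|\mathsf v|\ge|\mathsf v'|$. Define
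\[
Z_n:=Y\mathsf v^{\otimes n}-Y'\mathsf v'^{\otimes n},\qquad n\in\{r-2,r-1\}.
\]
The $n$-th derivative of $\phi_0$ in $\alpha$ differs from $(-1)^nn!\,Z_n$ by at most $C|l|$. With Step two this gives $\jet{\phi_0}_n\ge c(\mathcal N+|Z_n|)$. In view of \eqref{dec}, it is enough to find one of the two values of $n$ for which
\begin{equation}\label{goal}
\jet{\mathsf r(m)-\mathsf r(k)}_n\le C\delta'(\mathcal N+|Z_n|).
\end{equation}

Since $A\mathsf v=(1,K/J)$, there is $C_1$ such that $|\mathsf v|\ge C_1$ implies $|K(m)|\asymp|m|$, and so $|m||\mathsf v|\asymp|Y|$. The same holds for $\mathsf v'$. If $|\mathsf v|\le C_1$, then \eqref{goal} follows from \eqref{rb}. In general, \eqref{rb} bounds the left side of \eqref{goal} by
\[
C\delta'\big(\mathcal N+|Y||\mathsf v|^n+|Y'||\mathsf v'|^n\big).
\]
Fix a small constant $\vartheta_0$. If $|Z_n|\ge\vartheta_0(|Y||\mathsf v|^n+|Y'||\mathsf v'|^n)$ for one value of $n$, we are done. So we may assume $|\mathsf v|\ge C_1$ and
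\[
\vartheta:=\max_{n\in\{r-2,r-1\}}\frac{|Z_n|}{|Y||\mathsf v|^n}\le3\vartheta_0 .
\]
The identity $Z_{r-1}=Y\mathsf v^{\otimes(r-2)}\otimes(\mathsf v-\mathsf v')+Z_{r-2}\otimes\mathsf v'$ gives $|\mathsf v-\mathsf v'|\le2\vartheta|\mathsf v|$. The bound for $Z_{r-2}$ then gives $|Y-Y'|\le C\vartheta|Y|$.

Now $J=Y/|K/J|^2$, where $K/J$ is linear in $\mathsf v$ and $|K/J|\asymp|\mathsf v|$. Hence $|J(m)-J(k)|\le C\vartheta|J(m)|$, and then $|m-k|\le C\vartheta|m|$ because $m=J(m)\mathsf v$. By \eqref{rl}, the left side of \eqref{goal} is at most $C\delta'\vartheta|Y||\mathsf v|^n$. This equals $C\delta'|Z_n|$ for the value of $n$ that realizes $\vartheta$.
\end{proof}

\begin{lem}
If $\tau=\tau(d,\nu)$ is large, then $|\mathcal P\setminus\mathcal C_\varepsilon|\le C\gamma$.
\end{lem}
\begin{proof}
Fix a triple, and put $N:=\la l,m,k\ra$ and $\eta:=\eta(l,m,k)$. By construction, the $C^r$ norm of $\phi$ on $\mathcal O$ is at most $C(N/\gamma)^{C_2}$, where $C_2=C_2(d,\nu)$ does not depend on $\tau$. Cover $\mathcal O$ by cubes of side $c(\gamma/N)^{C_2}$. By Lemma \ref{trans}, on each cube that meets $\mathcal O_\gamma$ some directional derivative of $\phi$, of order at most $r-1$, has modulus at least $c$.

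Recall the elementary fact that $|g^{(j)}|\ge c$ on an interval, with $j\ge1$, implies $|\{|g|\le t\}|\le C_j(t/c)^{1/j}$. Together with Fubini's theorem it gives
\[
|\{A\in\mathcal O_\gamma:|\phi|\le2\eta\}|\le C(N/\gamma)^{d^2C_2}\eta^{1/r}.
\]
This holds for each $X_n$ and for $X_\infty$.

By \eqref{lip} and $(\mathcal P1)$, the divisors of $X_n$ and $X_\infty$ differ by less than $\eta$ once $n\ge C_3\log(N/\gamma)$, where $C_3$ is independent of $\gamma$ and of the triple. For these $n$, the set excluded by our triple lies in the sublevel set of $X_\infty$. The total measure that the triple excludes is therefore at most $CC_3(N/\gamma)^{d^2C_2+1-\tau/r}$. For large $\tau$ the sum over all triples is bounded by a constant times $\gamma$. Finally we integrate in $\xi$.
\end{proof}

\subsection{Linear stability}
Fix a point of $\mathcal C_\varepsilon$ and let $X=X_\infty$. Every relation $\doteq$ is now an equality. By \eqref{ident}, \eqref{iso} and \eqref{Lp},
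\begin{equation}\label{ex}
\mathcal L\tj_j=0,\qquad\ell_j(\tj_{j'})=0,\qquad\ell_j(\mathcal L'h)=(\Do-j)\ell_j(h).
\end{equation}
The form $\mathcal W(g,h):=(\partial_x^{-1}g,h)$ satisfies $\Do\mathcal W(g,h)=\mathcal W(\mathcal Lg,h)+\mathcal W(g,\mathcal Lh)$.

\medskip\noindent\textbf{Normal directions}. For $k\in S^c$ let $g_k:=\Psi e_k$. By \eqref{diag}, $\mathcal L'g_k=\Lambda_kg_k$. Hence $(\Do-j-\Lambda_k)\ell_j(g_k)=0$. Since $|\Re\Lambda_k|<1/2$, this forces $\ell_j(g_k)=0$. It follows that
\[
(\mathcal L-\Lambda_k)g_k=-\sum_jj\pi_j(g_k)\tj_j,\qquad\Do\mathcal W(g_k,\bar g_k)=2(\Re\Lambda_k)\,\mathcal W(g_k,\bar g_k).
\]
By \eqref{defs}, $\ii J(k)\mathcal W(h_k,\bar h_k)=1$. By \eqref{kam} and Lemma \ref{basis}, $|g_k-h_k|_b\lesssim\delta^{1/2}|k|^{-b}$ for any prescribed $b$, provided $\mathsf B$ is large. So $\mathcal W(g_k,\bar g_k)\ne0$, which is possible only if $\Re\Lambda_k=0$. We write $\Lambda_k=-\ii\mu_k$ and set
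\[
\tilde g_k:=g_k+\sum_jj\big[(\Do-\Lambda_k)^{-1}\pi_j(g_k)\big]\tj_j .
\]
The inverse exists by \eqref{G} with $m=0$, and $\mathcal L\tilde g_k=-\ii\mu_k\tilde g_k$. By \eqref{fr}, $\sum_k|\tilde g_k-g_k|_p\lesssim\delta^{1/2}$.

\medskip\noindent\textbf{Action directions}. Let $z_j:=-jQ\nj_j$, so that $\mathcal L'z_j=-j\nj_j$. By \eqref{ex}, $\ell_{j'}(z_j)=\delta_{jj'}$. Hence $\mathcal Lz_j=-\sum_{j'}j'\pi_{j'}(z_j)\tj_{j'}$. The functions
\[
\tilde z_j:=z_j+\sum_{j'}j'\big[\Do^{-1}\pi_{j'}(z_j)\big]\tj_{j'}
\]
therefore satisfy $\mathcal L\tilde z_j=-\sum_{j'}\mathsf T_{j'j}\tj_{j'}$, with $\mathsf T_{j'j}:=j'M_\varphi\pi_{j'}(z_j)$.

By \eqref{kam}, $\tj_j-\Psi e_{k_j}$ and $\nj_j-\Psi e_{-k_j}$ are $\lesssim\delta^{1/2}$. Since $Q\Psi e_{-k_j}=\Lambda_{-k_j}^{-1}\Psi e_{-k_j}$, so are $z_j-\Psi e_{-k_j}$, $\pi_{j'}(z_j)$ and $\tilde z_j-\Psi e_{-k_j}$.

\medskip\noindent\textbf{Conclusion of the proof of Theorem \ref{red-thm}}. Define
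\[
\mathbf\Psi(\mathsf x,\mathsf y,\mathsf z):=\sum_j\mathsf x_j\tj_j+\sum_j\mathsf y_j\tilde z_j+\sum_{k\in S^c}\mathsf z_k\tilde g_k .
\]
After relabeling the modes in $S$, $\mathbf\Psi(\varphi)$ differs from $\Psi(\varphi)$ by an operator of norm $\lesssim\delta^{1/2}$ on $H_0^p$. By Lemma \ref{basis} and \eqref{kam}, $\Psi(\varphi)^{\pm1}$ have norm $\lesssim1$ on $H_0^p$. So $\mathbf\Psi(\varphi)$ is an isomorphism, uniformly in $\varphi$.

By the identities above, $\mathbf\Psi(\omega t)$ maps solutions of \eqref{red} to solutions of the linearized equation, with arbitrary initial data. There are no other solutions. Indeed, let $h\in C(\R,H_0^p)$ be a solution with $h(0)=0$. For each solution $g$ built from finitely many modes, $\mathcal W(g,h)$ is constant in time, hence zero. At every time these $g$ are dense in $H^p_0$, so $h=0$. This completes the proofs of Theorems \ref{red-thm} and \ref{main}.\qed

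\end{document}
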